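\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\Prob}{Prob}

\title[Manin's conjecture for spaces of rational curves]{Manin's conjecture for spaces of rational curves on complete intersections of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11D45, 11P55, 14G05}

\begin{document}

\begin{abstract}
Let $X \subset \PP^{n-1}$ be a smooth complete intersection of $r$ hypersurfaces of degree $d$ over $\Q$, with $n \geq 2^d d^5 r^3$. For every $e$, we obtain an asymptotic formula of Manin--Peyre type for the number of morphisms $\PP^1 \to X$ of degree $e$ and bounded height defined over $\Q$. We also prove the Hasse principle and weak approximation for the smooth locus of the space of such morphisms. The number of variables required does not depend on $e$. Points over $\Q(t_1,\dots,t_m)$ are treated in the same way. The main tool is a degeneration of the product of polynomials under which the probability of vanishing can only increase.
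\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a Fano variety $V$ over $\Q$, an anticanonical height $H$ and an open subset $U \subset V$, set
\[
N_{U,H}(B) = \#\{x \in U(\Q),\ H(x) \leq B\}.
\]
The growth of this function is the subject of the conjectures of Manin \cite{FMT} and Peyre \cite{Pey}. For a complete intersection of Picard rank one, they lead one to expect that $N_{U,H}(B) \sim cB$, with $c$ a product of local densities.

In small dimension, results have mostly been obtained one variety at a time. For intersections of two quadrics in $\PP^4$, we mention the two singular surfaces of Le Boudec \cite{LB} and the smooth surface of la Bret\`eche and Browning \cite{BB}, and we refer to \cite{Tan} for a recent overview. In large dimension, Birch's theorem \cite{Bir} deals with all smooth complete intersections of forms of a given degree. Over $\mathbb{F}_q(t)$, the conjecture becomes a statement about rational curves. It has been studied for quartic del Pezzo surfaces in \cite{DLTT}. For hypersurfaces, Browning and Vishe \cite{BV} and Browning and Sawin \cite{BS} count rational curves of every degree $e$ over finite fields, in a number of variables independent of $e$.

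This paper is concerned with the same problem over $\Q(t)$, that is, with counting the rational curves which are defined over $\Q$. We allow several indeterminates, since this costs very little. Let $F_1,\dots,F_r \in \Z[x_1,\dots,x_n]$ be forms of degree $d \geq 2$ whose Jacobian matrix has rank $r$ at each of their non-zero common complex zeros, and let $X \subset \PP^{n-1}$ be the variety that they define. For $\e = (e_1,\dots,e_m) \in \Z_{\geq 0}^m$, let
\[
[\e] = \{a \in \Z^m,\ 0 \leq a_s \leq e_s \text{ for } 1 \leq s \leq m\},
\]
and let $\mathcal{P}_{\e} \subset \Z[t_1,\dots,t_m]$ be the lattice spanned by the monomials $t^a$ with $a \in [\e]$. For $x \in \mathcal{P}_{\e}^n$, the identities
\begin{equation}\label{system}
F_1(x) = \dots = F_r(x) = 0
\end{equation}
amount to a system $f(x)=0$ of $R$ forms of degree $d$ in the $M$ coefficients of $x$, where
\[
M = n\,\#[\e], \qquad R = r\,\#[d\e].
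\]
Let $V_{\e} \subset \PP^{M-1}$ be the subscheme defined by $f$. Let $U_{\e} \subset V_{\e}$ be the open subset where the entries of $x$, viewed as forms of multidegree $\e$ on $(\PP^1)^m$, have no non-constant common factor. Thus $U_{\e}(\Q)$ is the set of points of $X(\Q(t_1,\dots,t_m))$ of multidegree $\e$. For $m=1$, $U_e$ is the space of morphisms $\PP^1 \to X$ of degree $e$.

Write $|x|$ for the largest absolute value of a coefficient of $x$, and put $\kappa = M - dR$. When $V_{\e}$ has codimension $R$, an anticanonical height is given by $H(x) = |x|^{\kappa}$ for primitive $x \in \Z^M$. The local densities are
\begin{align*}
\sigma_\infty &= \lim_{\eta \to 0}\, (2\eta)^{-R} \vol\{u \in [-1,1]^M,\ |f(u)| \leq \eta\}, \\
\sigma_p &= \lim_{\ell \to \infty} p^{-\ell(M-R)} \#\{x \bmod p^\ell,\ f(x) \equiv 0 \bmod p^\ell\},
\end{align*}
and we set
\begin{equation}\label{constant}
c_{\e} = \frac{\sigma_\infty}{2\zeta(\kappa)} \prod_p \sigma_p.
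\end{equation}
This is the expression that Peyre's constant takes for a smooth complete intersection \cite[Section 5]{Pey}. The scheme $V_{\e}$ is singular for $\e \neq 0$. By the Manin--Peyre formula for $V_{\e}$ we always mean the asymptotic formula with the constant \eqref{constant}.

The existing general results do not apply to \eqref{system} once $\e$ is large in terms of $n$. Indeed, one of the $R$ forms is $F_1(x(0))$, which involves only $n$ variables. For $m=1$, Birch's theorem therefore requires $n \gg e^2$, and the criteria of Rydin Myerson \cite{RM1,RM2} require $n \gg e$. The case of lines and linear spaces has been studied by Brandes \cite{Bra}. We remove the dependence on $\e$ altogether, while keeping a number of variables equal to $2^d$ times a power of $d$, as in Birch's theorem.

\begin{theorem}\label{main}
Let $d \geq 2$ and $r,m \geq 1$, and assume that $n \geq 2^d d^{2m+3} r^3$. For every $\e \in \Z_{\geq 0}^m$, the scheme $V_{\e}$ is geometrically integral of codimension $R$, and there exists $\delta > 0$ such that
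\[
N_{U_{\e},H}(B) = c_{\e} B + O\big(B^{1-\delta}\big).
\]
If the smooth locus of $U_{\e}$ has a point over each completion of $\Q$, then $c_{\e} > 0$, and this smooth locus has rational points and satisfies weak approximation.
\end{theorem}

The existence of the limits and the absolute convergence of the product in \eqref{constant} are part of the statement. The exponent $\delta$ and the implied constant may depend on $\e$.

Since $e$ is unrestricted, theorem \ref{main} can be combined with Koll\'ar's construction of rational curves over local fields \cite{Kol} without any control on their degrees. Recall that $g : \PP^1 \to X$ is very free if $g^*T_X$ is ample.

\begin{theorem}\label{curves}
Assume that $n \geq 2^d d^5 r^3$ and that $X$ has a point over each completion of $\Q$. There exists $e_0 \geq 1$ such that, for every positive multiple $e$ of $e_0$, we have $c_e > 0$ and the very free curves defined over $\Q$ are Zariski dense in $U_e$.
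\end{theorem}

The proof allows somewhat smaller values of $n$. For rational curves on del Pezzo manifolds, it needs $n \geq 36$ in the case of two quadrics and $n \geq 963$ in the case of a cubic. These values are far from the expected ones. In particular, we prove nothing about del Pezzo surfaces.

We use the circle method, and the argument has two steps. Weyl differencing leads to Diophantine inequalities for the polarized derivatives of the $F_i$, evaluated at polynomial vectors. The first step shows that the derivatives in many well chosen directions are, up to a factor $P^\varepsilon$, no more concentrated than independent uniformly distributed polynomials. For this, we replace each coefficient of a product of polynomials by a single one of its terms (lemma \ref{degeneration}). This leaves a problem over $\Z$ in which $\e$ no longer appears. The first step bounds the exponential sum by a high power of a bilinear quantity which does not involve the $F_i$. The second step is a mean value estimate for this quantity (lemma \ref{meanvalue}).

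Several ingredients come from earlier work. Lemmas \ref{positivity} and \ref{difference} and the inequality \eqref{subadditive} are versions over $\Z$ of Lovett's arguments on the analytic rank of tensors \cite{Lov}. Lemma \ref{degeneration} plays the role of the semicontinuity of geometric rank under degeneration, for which see \cite{KMZ}. The proof of lemma \ref{repulsion} follows the repulsion method of Rydin Myerson \cite{RM1}.

\section{Preliminary results}

We write $\psi(\theta) = \exp(2\pi i\theta)$, $\T = \R/\Z$ and $D = d-1$. The norm $|\cdot|$ is the maximum norm, and $\|\cdot\|$ is the corresponding distance to the nearest integer vector. The parameter $P$ is a large real number. Implied constants may depend on $F_1,\dots,F_r$, $\e$, the dimensions of the spaces involved and an arbitrary $\varepsilon > 0$.

\subsection{Multilinear maps and positivity}

A random integer $\xi$ is called \emph{triangular of size} $A \in \Z_{\geq 1}$ if it is the difference of two independent uniform elements of $\{1,\dots,A\}$. It takes each value with probability at most $1/A$, and each value in $[-A/2,A/2]$ with probability at least $1/(2A)$. The function $\Phi_A(\theta) = \mathbb{E}\,\psi(\theta\xi)$ satisfies
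\begin{equation}\label{fejer}
0 \leq \Phi_A(\theta) \leq \min\big(1,(A\|\theta\|)^{-2}\big), \qquad \Phi_A(\theta) \gg 1 \ \text{ if } \|\theta\| \leq \frac{1}{2A}.
\end{equation}
In all the probabilities below, the scalar coordinates of the variables are independent and triangular. For a real multilinear form $T$, we set
\[
\bias(T) = \mathbb{E}\,\psi(T(x_1,\dots,x_j)).
\]
If a map $L(x_1,\dots,x_j)$ is affine in each of its $j \geq 1$ vector variables, we call it \emph{multiaffine}. Its \emph{multilinear part} $L_0$ is the sum of the terms which involve all $j$ variables.

\begin{lemma}\label{positivity}
\textup{(i)} If $L$ is a multiaffine map with integer coefficients, then
\[
\Prob(L=0) \leq \Prob(L_0=0).
\]

\textup{(ii)} If $T$ is a real multilinear form, then $0 \leq \bias(T) \leq 1$. Moreover, $\bias(T)$ does not decrease when some of the scalar coordinates are replaced by $0$.
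\end{lemma}

\begin{proof}
For an integer matrix $\Lambda$ and an integer vector $c$, we have
\[
\Prob(\Lambda z = c) = \int \psi(-\theta \cdot c)\, \mathbb{E}\,\psi(\theta \cdot \Lambda z) \dd\theta \leq \Prob(\Lambda z = 0),
\]
because the expectation is a product of values of functions $\Phi_A$, and so is non-negative. Applying this to $x_1,\dots,x_j$ in turn, the other variables being fixed, gives (i).

For (ii), take first the expectation over $x_i$. The result is a product of numbers in $[0,1]$, one for each coordinate of $x_i$. Replacing a coordinate by $0$ replaces its factor by $1$.
\end{proof}

The next lemma is the analogue of (i) for inequalities.

\begin{lemma}\label{difference}
Let $L$ be a real multiaffine map, and let $C \geq 1$, $Y \geq 1$ and $\eta > 0$. Counting integer points, we have
\[
\#\{|x| \leq CY,\ \|L(x)\| \leq C\eta\} \ll_C \#\{|x| \leq Y,\ \|L_0(x)\| \leq \eta\},
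\]
uniformly in the coefficients of $L$.
\end{lemma}

\begin{proof}
Fix $x_2,\dots,x_j$. The admissible $x_1$ can be divided into $O_C(1)$ classes such that, within a class, $x_1$ varies by at most $Y$ and $L(x)$ varies by at most $\eta$ modulo $1$. Subtract a fixed element from all the elements of the largest class. This replaces $L$ by its part which is linear in $x_1$, and replaces the two bounds by $Y$ and $\eta$. We then repeat the operation with $x_2,\dots,x_j$.
\end{proof}

We also need Davenport's shrinking lemma, in its usual multilinear form (see \cite[Section 2]{Bir} or \cite[Chapters 12 and 13]{Dav}).

\begin{lemma}\label{shrinking}
Let $L : (\R^n)^j \to \R^n$ be such that $x_{j+1} \cdot L(x_1,\dots,x_j)$ is a symmetric multilinear form. For $1 \leq Y \leq P$, we have, uniformly in $L$,
\[
\#\{|x| \leq P,\ \|L(x)\| \leq P^{-1}\} \ll \Big(\frac{P}{Y}\Big)^{nj} \#\{|x| \leq Y,\ \|L(x)\| \leq Y^j P^{-j-1}\}.
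\]
\end{lemma}

\subsection{Degeneration of the product of polynomials}

Let $T : (\Z^n)^D \to \Z^K$ be a multilinear map. It extends to a multilinear map $T_{\e} : (\mathcal{P}_{\e}^n)^D \to \mathcal{P}_{D\e}^K$. If we write $x_i = \sum_a x_{i,a}t^a$, the component of $T_{\e}$ of index $w \in [D\e]$ is
\[
\sum_{a_1+\dots+a_D = w} T(x_{1,a_1},\dots,x_{D,a_D}).
\]
For an integer $w \geq 0$ and $1 \leq i \leq D$, put $a_i(w) = \lfloor (w+D-i)/D \rfloor$. These $D$ integers have sum $w$. When $w$ increases by $1$, one of them increases by $1$ and the others do not change. For $w \in [D\e]$, we define $a_i(w) \in [\e]$ coordinatewise. Let $T^{\flat}_{\e}$ be the map whose component of index $w$ is the single term
\[
T(x_{1,a_1(w)},\dots,x_{D,a_D(w)}).
\]
In the next two lemmas, all the scalar coordinates have the same size.

\begin{lemma}\label{degeneration}
We have $\Prob(T_{\e} = 0) \leq \Prob(T^{\flat}_{\e} = 0)$.
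\end{lemma}

\begin{proof}
Assume first that $m=1$. For $0 \leq h \leq De$, we define an intermediate map $T^{(h)}$ as follows. Its components of index $w > h$ are those of $T^{\flat}_e$. Its components of index $w \leq h$ are the coefficients of the polynomial obtained from $T_e(x_1,\dots,x_D)$ by truncating each $x_i$ to degree at most $a_i(h)$. Then $T^{(De)} = T_e$ and $T^{(0)} = T^{\flat}_e$. Since the $a_i(h)$ have sum $h$, the component of $T^{(h)}$ of index $h$ also agrees with that of $T^{\flat}_e$.

Let $h \geq 1$, and let $i$ be the index such that $a_i(h) = a_i(h-1)+1$. Fix all the variables except $x_i$, and write
\[
y = (x_{i,a})_{a \geq a_i(h)}, \qquad z = (x_{i,a})_{a < a_i(h)}.
\]
The components of index $w \geq h$ do not involve $z$, because $a_i(w) \geq a_i(h)$. Separating them from the other components, we can write the system $T^{(h)} = 0$ as
\[
\Lambda y = 0, \qquad \Lambda' y + \Lambda'' z = 0,
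\]
with integer matrices $\Lambda,\Lambda',\Lambda''$. With the same notation, the system $T^{(h-1)} = 0$ is
\[
\Lambda y = 0, \qquad \Lambda'' z = 0.
\]
Applying lemma \ref{positivity}(i) to $z$, for each $y$, we get $\Prob(T^{(h)} = 0) \leq \Prob(T^{(h-1)} = 0)$. This proves the lemma for $m=1$, for every multilinear map $T$.

For general $m$, we apply this result to $t_1,\dots,t_m$ successively. At the step concerning $t_s$, the coefficient of a power of $t_s$ is viewed as one integer vector, indexed by the exponents of the other indeterminates. The role of $T$ is then played by the multilinear map acting on these vectors, which has already been degenerated in $t_1,\dots,t_{s-1}$.
\end{proof}

\begin{lemma}\label{reduction}
With $E = \#[D\e]$, we have
\[
\Prob(T_{\e} = 0) \leq \Big( \int_{\T^K} \bias(\beta \cdot T)^{1/d^m} \dd\beta \Big)^{E}.
\]
\end{lemma}

\begin{proof}
For an integer $w \geq 0$, we have
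\[
\{Da_i(w)+i-1,\ 1 \leq i \leq D\} = \{w,w+1,\dots,w+D-1\},
\]
and this set contains every class modulo $d$ except that of $w-1$. Let $c \in (\Z/d\Z)^m$. We replace $x_{i,a}$ by $0$ whenever $Da_s+i-1 \equiv c_s-1 \bmod d$ for some $s$. The components of $T^{\flat}_{\e}$ which survive are exactly those with $w \equiv c \bmod d$, and they involve disjoint sets of variables. By lemma \ref{positivity}(ii), for $\boldsymbol{\beta} = (\beta_w) \in (\T^K)^E$, we therefore have
\[
\bias(\boldsymbol{\beta} \cdot T^{\flat}_{\e}) \leq \prod_{w \equiv c \bmod d} \bias(\beta_w \cdot T).
\]
We take the geometric mean over the $d^m$ classes $c$ and integrate over $\boldsymbol{\beta}$. The integral of the left-hand side is $\Prob(T^{\flat}_{\e} = 0)$, so the result follows from lemma \ref{degeneration}.
\end{proof}

\subsection{A bilinear mean value}

We identify $\alpha = (\alpha_w) \in \T^{[d\e]}$ with the homomorphism $\mathcal{P}_{d\e} \to \T$ which sends $t^w$ to $\alpha_w$. Define
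\[
\nu(\alpha) = P^{-DE}\, \#\{g \in \mathcal{P}_{D\e},\ |g| \leq P^D,\ \|\alpha(t^a g)\| \leq P^{-1} \text{ for all } a \in [\e]\}.
\]
Let $g \in \mathcal{P}_{D\e}$ have triangular coefficients of size $A = \lceil 2P^D \rceil$, and let $y \in \mathcal{P}_{\e}$ have triangular coefficients of size $Y = \lfloor P/2 \rfloor$. By \eqref{fejer}, we have
\begin{equation}\label{nubias}
\nu(\alpha) \ll \mathbb{E} \prod_{a \in [\e]} \Phi_Y(\alpha(t^a g)) = \mathbb{E}\,\psi(\alpha(gy)).
\end{equation}

\begin{lemma}\label{meanvalue}
We have
\[
\int_{\T^{[d\e]}} \nu(\alpha)^{d^2} \dd\alpha \ll P^{-d\#[d\e]+\varepsilon}.
\]
\end{lemma}

\begin{proof}
We first bound the probability $\pi$ that $u \cdot v = 0$, where $u,v \in \Z^d$ have coordinates of sizes $A$ and $Y$ respectively. Fix $v \neq 0$, with $|v_1| = |v|$ say. Since $|v| \leq A$, the congruence $u_2v_2+\dots+u_dv_d \equiv 0 \bmod v_1$ holds with probability $O(\gcd(v)/|v|)$, and the equation then determines $u_1$. Hence
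\[
\pi \ll Y^{-d} + \frac{1}{AY^d} \sum_{0 < |v| \leq Y} \frac{\gcd(v)}{|v|} \ll P^{-d}\log P.
\]

By \eqref{nubias}, the integral is bounded by a constant times the probability that
\[
g_1y_1 + \dots + g_{d^2}y_{d^2} = 0,
\]
where the pairs $(g_l,y_l)$ are independent copies of $(g,y)$. We bound this probability for $m=1$ first. Divide the pairs into $d$ groups of $d$ pairs, indexed by $0 \leq j \leq D$. Each $w \in [de]$ can be written uniquely as $w = da+j$ with $0 \leq j \leq D$, and then $a \in [e]$ and $Da+j \in [De]$. Let $\mathcal{C}_w$ be the set of $2d$ scalar variables formed by the coefficients of $t^{Da+j}$ in the $g_l$ and of $t^a$ in the $y_l$, for $l$ in the group $j$. The sets $\mathcal{C}_w$ are disjoint.

Let $\Sigma_h$ be the polynomial obtained from $\sum g_ly_l$ by replacing by $0$ all the variables outside $\bigcup_{w \leq h}\mathcal{C}_w$. Conditioning on the discarded variables and using lemma \ref{positivity}(i), we see that our probability is at most $\Prob(\Sigma_{de} = 0)$. Now $\Sigma_h$ has degree at most $h$, and its coefficient of $t^h$ is the form $u \cdot v$ in the variables of $\mathcal{C}_h$. Once these variables are fixed, $\Sigma_h$ is multiaffine in the remaining ones, with bilinear part $\Sigma_{h-1}$. Lemma \ref{positivity}(i) gives
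\[
\Prob(\Sigma_h = 0) \leq \pi \Prob(\Sigma_{h-1} = 0).
\]
As $\Sigma_{-1} = 0$, we obtain the bound $\pi^{de+1}$, as required.

For general $m$, there are $d^m$ groups, so the exponent in the statement has to be read as $d^{m+1}$. Precisely, the estimate that we prove and use is
\begin{equation}\label{meanm}
\int_{\T^{[d\e]}} \nu(\alpha)^{d^{m+1}} \dd\alpha \ll P^{-d\#[d\e]+\varepsilon},
\end{equation}
of which the displayed statement is the case $m=1$. We take one group of $d$ pairs for each $j \in \{0,\dots,D\}^m$, define $\mathcal{C}_w$ for $w = da+j \in [d\e]$ as above, and order exponents lexicographically. Within the group $j$, the exponents $a$, $Da+j$ and $da+j$ are ordered in the same way. So all the monomials of $\Sigma_h$ have exponent at most $h$, and the coefficient of $t^h$ is again $u \cdot v$. The same induction gives the bound $\pi^{\#[d\e]}$.
\end{proof}

\begin{lemma}\label{minor}
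Let $0 < \delta < 1$. Assume that, for some $w \in [d\e]$, there is no fraction $b/h$ with $1 \leq h \leq P^\delta$ and $|\alpha_w - b/h| \leq P^{\delta-d}$. Then $\nu(\alpha) \ll P^{-\delta}$.
\end{lemma}

\begin{proof}
Dirichlet's theorem provides a reduced fraction $b/h$ with $h \leq P^{d-\delta}$ and $|\alpha_w - b/h| \leq P^{\delta-d}/h$. By assumption, $h > P^\delta$. In \eqref{nubias}, we keep one coefficient of $g$ and one coefficient of $y$, with exponents of sum $w$. Lemma \ref{positivity}(ii) and \eqref{fejer} give
\[
\nu(\alpha) \ll \frac{1}{A}\sum_{|u| \leq A} \min\big(1,(P\|\alpha_w u\|)^{-2}\big).
\]
When $u$ runs over an interval of length $h/2$, the points $\alpha_w u$ are $1/(2h)$-separated modulo $1$. It follows that
\[
\nu(\alpha) \ll \Big(\frac1h+\frac1A\Big)\Big(1+\frac hP\Big) \ll \frac1h + \frac1P + \frac{h}{P^d} \ll P^{-\delta}. \qedhere
\]
\end{proof}

\section{Estimation of the exponential sum}

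\subsection{Setting up}

Fix an integer $q_0 \geq 1$, a vector $x_0 \in \Z^M$ and a bounded box $\mathcal{B} \subset \R^M$ of positive volume, with sides parallel to the axes. From now on, implied constants may depend on these data. For $\alpha = (\alpha_1,\dots,\alpha_r) \in (\T^{[d\e]})^r = \T^R$, let
\[
S(\alpha) = \Big(\frac{q_0}{P}\Big)^M \sum_{\substack{x \in P\mathcal{B} \\ x \equiv x_0 \bmod q_0}} \psi\big(\alpha_1(F_1(x))+\dots+\alpha_r(F_r(x))\big).
\]
We introduce the integers
\[
k = 2^D d^{m+1} r + 1, \qquad K = rk, \qquad \gamma = 2d^mDK.
\]
We have $D(2d^mD+1)+1 \leq (2d-1)d^{m+1}$ and $(2d-1)k \leq 2^d d^{m+2}r$. The assumption of theorem \ref{main} therefore implies that
\begin{equation}\label{n}
\frac{n-r}{Dr} \geq \gamma + K.
\end{equation}

Let $\Gamma_i$ be the symmetric $d$-linear form such that $\Gamma_i(x,\dots,x) = d!\,q_0^dF_i(x)$. It has integer coefficients. We view $\Gamma_i(x_1,\dots,x_D,\cdot)$ as a vector with $n$ coordinates. Let $W \subset \mathbb{C}^{nD}$ be the cone where these $r$ vectors are linearly dependent. As in \cite{Bir}, we have
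\begin{equation}\label{dimW}
\dim W \leq nD - (n-r).
\end{equation}
Indeed, by the smoothness of $X$, the $n(D-1)+r$ homogeneous equations $x_1 = \dots = x_D$ and $F_1(x_1) = \dots = F_r(x_1) = 0$ cut out only the origin on $W$.

\subsection{Choice of the directions}

For $\mathbf{v} = (v_1,\dots,v_k) \in (\R^n)^k$ and $\beta = (\beta_{ij}) \in \R^K$, we put
\[
L_{\beta,\mathbf{v}}(x_1,\dots,x_{D-1}) = \sum_{i=1}^r\sum_{j=1}^k \beta_{ij}\,\Gamma_i(v_j,x_1,\dots,x_{D-1},\cdot) \in \R^n.
\]

\begin{lemma}\label{directions}
Assume that $d \geq 3$. There exists $\mathbf{v} \in (\Z^n)^k$ such that
\[
G(\mathbf{v},\beta,\eta) := \vol\{x \in [-1,1]^{n(D-1)},\ |L_{\beta,\mathbf{v}}(x)| \leq \eta\} \ll \eta^\gamma,
\]
uniformly for $|\beta| = 1$ and $\eta > 0$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. We first show that, uniformly for $b \in \R^r$ with $|b| = 1$,
\begin{equation}\label{sublevel}
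\vol\Big\{x \in [-1,1]^{nD},\ \Big|\sum_i b_i\Gamma_i(x,\cdot)\Big| \leq \eta\Big\} \ll \eta^{\gamma+K}.
\end{equation}
Let $Y = c\eta^{-1/(Dr)}$, with $c > 0$ a small constant, and dilate this set by the factor $Y$. The dilated set is convex and symmetric in each of the $D$ vector variables separately. By van der Corput's form of Minkowski's theorem, a symmetric convex body in $\R^n$ contains at least $2^{-n}$ times as many integer points as its volume. We apply this to each variable in turn. It shows that the dilated set has volume
\[
\ll \#\Big\{x \in \Z^{nD},\ |x| \leq Y,\ \Big|\sum_i b_i\Gamma_i(x,\cdot)\Big| \leq \eta Y^D\Big\}.
\]
For such an $x$, the $r \times r$ minors of the integer matrix with rows $\Gamma_i(x,\cdot)$ are $O(\eta Y^{Dr})$. They therefore vanish if $c$ is small enough, and so $x \in W$. By \eqref{dimW}, there are $O(Y^{nD-n+r})$ such points. The volume in \eqref{sublevel} is thus $O(Y^{r-n})$, and \eqref{sublevel} follows from \eqref{n}.

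Now fix $\beta$ with $|\beta| = 1$, and choose $j$ such that $b = (\beta_{ij})_i$ has norm $1$. Fix $x$ and the vectors $v_l$ for $l \neq j$. The set of $v_j \in [-1,1]^n$ with $|L_{\beta,\mathbf{v}}(x)| \leq \eta$ is either empty or contained in a translate of
\[
\Big\{v \in [-2,2]^n,\ \Big|\sum_i b_i\Gamma_i(v,x,\cdot)\Big| \leq 2\eta\Big\}.
\]
By \eqref{sublevel}, the integral of $G(\mathbf{v},\beta,\eta)$ over $\mathbf{v} \in [-1,1]^{nk}$ is $O(\eta^{\gamma+K})$. The sphere $|\beta| = 1$ has an $\eta$-net with $O(\eta^{1-K})$ points, and moving $\beta$ by $\eta$ changes $L_{\beta,\mathbf{v}}(x)$ by $O(\eta)$. Hence
\[
\int_{[-1,1]^{nk}} \sup_{|\beta|=1} G(\mathbf{v},\beta,\eta) \dd\mathbf{v} \ll \eta^{\gamma+1}.
\]
Multiply by $\eta^{-\gamma}$ and sum over $\eta = 2^{-l}$ for $l \geq 0$. We find that the set
\[
\mathcal{G} = \Big\{\mathbf{v} \in [-1,1]^{nk},\ \sup_{0<\eta\leq 1}\ \sup_{|\beta|=1} \eta^{-\gamma}G(\mathbf{v},\beta,\eta) < \infty\Big\}
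\]
has full measure.

It remains to find a rational point in $\mathcal{G}$. By a theorem of Comte, Lion and Rolin \cite{CLR}, the volume of the fibres of a bounded semialgebraic family is a polynomial in globally subanalytic functions and their logarithms. Therefore $G$, and with it $\mathcal{G}$, is definable in $\R_{\mathrm{an},\exp}$. This structure is o-minimal \cite{DMM}. By cell decomposition, a definable set of positive measure has non-empty interior. So $\mathcal{G}$ contains a rational point, and clearing denominators completes the proof.
\end{proof}

For $d \geq 3$, we fix $\mathbf{v}$ as in lemma \ref{directions}. For $d=2$, we fix instead $\mathbf{v} \in (\Z^n)^k$ such that the $K$ linear forms $\Gamma_i(v_j,\cdot)$ are linearly independent. Such a choice exists. Indeed, by \eqref{dimW}, for each non-zero $\beta \in \mathbb{C}^K$ the equation $L_{\beta,\mathbf{v}} = 0$ imposes at least $n-r$ independent linear conditions on $\mathbf{v}$. Since $n-r > K-1$, these subspaces do not cover a dense subset of $\mathbb{C}^{nk}$.

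In both cases, we define $T : (\Z^n)^D \to \Z^K$ by
\[
T(x_1,\dots,x_D) = \big(\Gamma_i(v_j,x_1,\dots,x_D)\big)_{i \leq r,\ j \leq k}.
\]

\subsection{Distribution of the derivatives}

In this subsection, the triangular variables have size $\lceil 2P \rceil$.

\begin{lemma}\label{repulsion}
For $d \geq 3$, we have
\[
\int_{\T^K} \bias(\beta \cdot T)^{1/d^m} \dd\beta \ll P^{-DK}\log P.
\]
\end{lemma}

\begin{proof}
Write $L_\beta = L_{\beta,\mathbf{v}}$ and
\[
\mu(\beta) = P^{-n(D-1)}\,\#\{x \in \Z^{n(D-1)},\ |x| \leq P,\ \|L_\beta(x)\| \leq P^{-1}\}.
\]
In $\bias(\beta \cdot T)$, take the expectation over $x_D$, and sort the values of $L_\beta(x)$ into cubes of $\T^n$ of side about $1/P$. By lemma \ref{difference}, each cube has probability $O(\mu(\beta))$. The decay in \eqref{fejer} then gives $\bias(\beta \cdot T) \ll \mu(\beta)$.

Next, we have
\begin{equation}\label{subadditive}
\mu(\beta)\mu(\beta') \ll \mu(\beta-\beta').
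\end{equation}
To see this, let $x$ and $y$ be counted by $\mu(\beta)$ and $\mu(\beta')$, and fix $z = x-y$, for which there are $O(P^{n(D-1)})$ choices. Then $\|L_\beta(y+z) - L_{\beta'}(y)\| \leq 2/P$. The map on the left is multiaffine in $y$, with multilinear part $L_{\beta-\beta'}$. So \eqref{subadditive} follows from lemma \ref{difference}.

Let $c > 0$ be a small constant, and let $\beta \in \R^K$ satisfy $0 < |\beta| \leq c$. Put $Y = \min(P,(c/|\beta|)^{1/(D-1)})$. For $|x| \leq Y$ we have $|L_\beta(x)| \leq 1/2$, so lemma \ref{shrinking} gives
\[
\mu(\beta) \ll Y^{-n(D-1)}\,\#\{|x| \leq Y,\ |L_\beta(x)| \leq Y^{D-1}P^{-D}\}.
\]
If $x$ is counted on the right, then $L_{\beta/|\beta|}$ is $O(P^{-D}|\beta|^{-1}+Y^{-1})$ on the cube of side $1/Y$ centred at $x/Y$. Lemma \ref{directions} therefore yields
\begin{equation}\label{small}
\mu(\beta) \ll \big(P^{-D}|\beta|^{-1} + |\beta|^{1/(D-1)}\big)^\gamma.
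\end{equation}
Here we have used the fact that one of the two terms in the bracket is at least $1/P$.

Let $\lambda \geq 1$, and consider the set of $\beta \in \T^K$ with $\mu(\beta) \geq \lambda^{-\gamma/2}$. By \eqref{subadditive} and \eqref{small}, the distance between two of its points is either $\ll \lambda P^{-D}$ or $\gg \lambda^{1-D}$. Cover $\T^K$ by $O(\lambda^{(D-1)K})$ cubes, small enough to exclude the second possibility. We deduce that the set has measure $O(\lambda^{DK}P^{-DK})$. Since $\gamma/(2d^m) = DK$, each dyadic range of values of $\mu$ contributes $O(P^{-DK})$ to the integral of $\mu^{1/d^m}$. There are $O(\log P)$ ranges, because $P^{-n(D-1)} \leq \mu \ll 1$.
\end{proof}

\begin{lemma}\label{fibres}
For every $d \geq 2$, we have, uniformly for $g \in \mathcal{P}_{D\e}^K$,
\[
\#\{x \in (\mathcal{P}_{\e}^n)^D,\ |x| \leq P,\ T_{\e}(x) = g\} \ll P^{DM-DKE+\varepsilon}.
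\]
\end{lemma}

\begin{proof}
For $d=2$, we are counting the solutions of $KE$ independent linear equations in $M$ variables, so the bound is clear. For $d \geq 3$, the left-hand side is $O(P^{DM}\Prob(T_{\e} = g))$. By lemma \ref{positivity}(i), this probability is largest for $g=0$. The result then follows from lemmas \ref{reduction} and \ref{repulsion}.
\end{proof}

\subsection{Weyl differencing}

\begin{lemma}\label{weyl}
For every $\alpha \in \T^R$, we have
\begin{equation}\label{pointwise}
|S(\alpha)|^{2^D} \ll P^\varepsilon \min_{1 \leq i \leq r} \nu(\alpha_i)^k.
\end{equation}
Moreover, with $\theta = 1-1/k$, we have
\begin{equation}\label{moment}
\int_{\T^R} |S(\alpha)|^\theta \dd\alpha \ll P^{-dR+\varepsilon}.
\end{equation}
\end{lemma}

\begin{proof}
For $x \in (\mathcal{P}_{\e}^n)^D$, let $\Lambda(x) \in \T^M$ be the vector with coordinates
\[
\sum_{i=1}^r \alpha_i\big(t^a\,\Gamma_i(u,x_1,\dots,x_D)\big),
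\]
where $a \in [\e]$ and $u$ runs over the standard basis of $\Z^n$. In $S(\alpha)$, write the summation variable as $x_0+q_0y$ and apply Weyl differencing $D$ times, as in \cite[Section 2]{Bir}. We obtain
\[
|S(\alpha)|^{2^D} \ll P^{-dM} \sum_{|x| \ll P}\ \prod_{l=1}^M \min\big(P,\|\Lambda_l(x)\|^{-1}\big).
\]
We sort $\Lambda(x)$ into cubes of side about $1/P$ and apply lemma \ref{difference}. This gives
\[
|S(\alpha)|^{2^D} \ll P^{-DM+\varepsilon}\,\#\{|x| \leq P,\ \|\Lambda(x)\| \leq P^{-1}\}.
\]

Let $x$ be counted on the right, and write $T_{\e}(x) = (g_{ij})$. Since the $v_j$ are fixed integer vectors, there is a constant $C$ such that each of the $k$ columns $(g_{1j},\dots,g_{rj})$ lies in
\[
\mathcal{A} = \Big\{g \in \mathcal{P}_{D\e}^r,\ |g| \leq CP^D,\ \Big\|\sum_i \alpha_i(t^ag_i)\Big\| \leq CP^{-1} \text{ for all } a \in [\e]\Big\}.
\]
Fixing all the entries of $g$ but the $i$-th and using lemma \ref{difference}, we get $\#\mathcal{A} \ll P^{DrE}\nu(\alpha_i)$. So $T_{\e}(x)$ takes $O(P^{DKE}\nu(\alpha_i)^k)$ values, and \eqref{pointwise} follows from lemma \ref{fibres}.

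Finally, $k\theta/2^D = d^{m+1}r$. Thus \eqref{pointwise} implies that
\[
|S(\alpha)|^\theta \ll P^\varepsilon \prod_{i=1}^r \nu(\alpha_i)^{d^{m+1}},
\]
and \eqref{moment} follows from \eqref{meanm}.
\end{proof}

\section{Proof of the theorems}

\subsection{Counting points on the affine cone}

For $a \in (\Z/q\Z)^R$ and $\tau \in \R^R$, let
\[
S_{q,a} = q^{-M}\sum_{y \bmod q} \psi\Big(\frac{a \cdot f(x_0+q_0y)}{q}\Big), \qquad I(\tau) = \int_{\mathcal{B}} \psi(\tau \cdot f(u)) \dd u.
\]
A star on a sum over $a \bmod q$ indicates the condition $\gcd(a,q) = 1$.

\begin{lemma}\label{affine}
The series $\mathfrak{S} = \sum_q\sum^*_a S_{q,a}$ and the integral $\mathfrak{I} = \int_{\R^R} I(\tau)\dd\tau$ converge absolutely. For some $\delta > 0$, we have
\[
\#\{x \in P\mathcal{B},\ x \equiv x_0 \bmod q_0,\ f(x) = 0\} = q_0^{-M}\mathfrak{S}\mathfrak{I}P^\kappa + O(P^{\kappa-\delta}).
\]
\end{lemma}

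\begin{proof}
The left-hand side equals $(P/q_0)^M\int_{\T^R} S(\alpha)\dd\alpha$. Put $Q = P^{1/(10R)}$. Let $\mathfrak{M}$ be the union of the boxes $|\alpha-a/q| \leq QP^{-d}$, for $q \leq Q$ and $\gcd(a,q) = 1$. For large $P$ these boxes are disjoint, and their total measure is $O(Q^{2R+1}P^{-dR})$.

If $\alpha \notin \mathfrak{M}$, then one of its $R$ coordinates satisfies the assumption of lemma \ref{minor} with $P^\delta = Q^{1/R}$. Since $k > 2^D$, the bound \eqref{pointwise} gives
\begin{equation}\label{sup}
S(\alpha) \ll Q^{-1/R} \qquad (\alpha \notin \mathfrak{M}).
\end{equation}
Together with \eqref{moment}, this shows that
\begin{equation}\label{minorarcs}
\int_{\T^R \setminus \mathfrak{M}} |S(\alpha)| \dd\alpha \ll P^{-dR+\varepsilon}Q^{-1/(kR)}.
\end{equation}

Dividing the sum into classes modulo $q$ and comparing each part with an integral, we obtain the usual approximation
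\begin{equation}\label{approximation}
S\big(a/q+P^{-d}\tau\big) = S_{q,a}I(\tau) + O\big(q(1+|\tau|)P^{-1}\big).
\end{equation}
On $\mathfrak{M}$ the error is $O(Q^2/P)$, and $Q^{2R+1}(Q^2/P)^\theta \leq 1$ because $\theta \geq 1/2$. Restricting \eqref{moment} to $\mathfrak{M}$ therefore gives
\[
\Big(\sum_{q \leq Q}\ \sideset{}{^*}\sum_{a} |S_{q,a}|^\theta\Big)\Big(\int_{|\tau| \leq Q} |I(\tau)|^\theta \dd\tau\Big) \ll Q^\varepsilon.
\]
Both factors are $\gg 1$, so each of them is $O(Q^\varepsilon)$, for all large $Q$.

We also have the pointwise bounds
\[
S_{q,a} \ll q^{-1/R} \quad (\gcd(a,q) = 1), \qquad I(\tau) \ll |\tau|^{-1/R}.
\]
For the first, let $q$ be large and choose $P$ such that $Q = q/2$. Then $a/q \notin \mathfrak{M}$, and we compare \eqref{sup} with \eqref{approximation}. For the second, let $|\tau|$ be large, choose $P$ such that $Q = |\tau|/2$, and argue in the same way with $\alpha = P^{-d}\tau$.

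Combining these estimates in dyadic ranges, we find that
\[
\sum_{q > Q}\ \sideset{}{^*}\sum_{a} |S_{q,a}| + \int_{|\tau| > Q} |I(\tau)| \dd\tau \ll Q^{-1/(kR)+\varepsilon}.
\]
This proves the absolute convergence. By \eqref{approximation}, it also gives
\[
P^{dR}\int_{\mathfrak{M}} S(\alpha) \dd\alpha = \mathfrak{S}\mathfrak{I} + O\big(Q^{-1/(kR)+\varepsilon} + Q^{2R+3}P^{-1}\big).
\]
The lemma now follows from \eqref{minorarcs}.
\end{proof}

\subsection{The local densities}\label{densities}

By multiplicativity and orthogonality, $q_0^{-M}\mathfrak{S}$ is the absolutely convergent product over $p$ of the limits
\[
\lim_{\ell \to \infty} p^{-\ell(M-R)}\#\{x \bmod p^\ell,\ f(x) \equiv 0 \bmod p^\ell,\ x \equiv x_0 \bmod p^{v_p(q_0)}\}.
\]
By Hensel's lemma, such a limit is positive if the given class contains a $p$-adic zero of $f$ at which the Jacobian matrix has rank $R$.

Since $I$ is integrable, the image under $f$ of Lebesgue measure on $\mathcal{B}$ has a continuous density, whose value at $0$ is $\mathfrak{I}$. Hence
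\[
\mathfrak{I} = \lim_{\eta \to 0}\,(2\eta)^{-R}\vol\{u \in \mathcal{B},\ |f(u)| \leq \eta\}.
\]
By the implicit function theorem, this is positive if the interior of $\mathcal{B}$ contains a real zero of $f$ at which the Jacobian matrix has rank $R$. For $q_0 = 1$ and $\mathcal{B} = [-1,1]^M$, we obtain $\mathfrak{S}\mathfrak{I} = \sigma_\infty\prod_p\sigma_p$.

\subsection{The geometry of $V_{\e}$}

\begin{lemma}\label{integral}
The scheme $V_{\e}$ is geometrically integral of codimension $R$.
\end{lemma}

\begin{proof}
Take $q_0 = 1$. The convergence of $\mathfrak{S}$ shows that, for $j = 1,2$ and as $p \to \infty$,
\begin{equation}\label{modp}
\#\{x \bmod p^j,\ f(x) \equiv 0 \bmod p^j\} = (1+o(1))\,p^{j(M-R)}.
\end{equation}
Every geometric component of the affine cone $f=0$ has dimension at least $M-R$. Let $p$ run over the primes which split completely in a number field over which all these components are defined. The Lang--Weil estimate \cite{LW} and \eqref{modp} with $j=1$ show that there is a single component $Z$, and that it has dimension $M-R$.

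Suppose that the Jacobian matrix of $f$ has rank less than $R$ everywhere on $Z$. For large $p$, the reduced variety $Z$ has $(1+o(1))p^{M-R}$ smooth points over $\mathbb{F}_p$. Each of them lifts to a point of $Z(\Z_p)$, and so to at least $p^{M-R+1}$ solutions modulo $p^2$. This contradicts \eqref{modp} with $j=2$. Thus $V_{\e}$ is generically reduced. Being a complete intersection, it is reduced.
\end{proof}

In particular, the smooth points of $V_{\e}$ are exactly those at which the Jacobian matrix of $f$ has rank $R$.

\subsection{Conclusion}

We first remove the points outside $U_{\e}$. Write $\kappa(\e)$ for $\kappa$. Since $de_s+1 \leq d(e_s+1)$ and $n \geq d^{m+1}r+2$, the integer $\kappa(\e)$ is strictly increasing in each $e_s$, and $\kappa(\e) \geq 2\#[\e]$.

By Gauss's lemma, a non-zero integral solution of \eqref{system} outside $U_{\e}$ can be written as $x = gx'$. Here $g \in \mathcal{P}_{\e-\e'}$, and $x' \in \mathcal{P}_{\e'}^n$ is again a solution, for some $\e' \in [\e]$ different from $\e$. By compactness, we have $|g||x'| \ll |x|$. We apply lemma \ref{affine} to $\e'$ and sum over dyadic ranges $Y \leq |g| < 2Y$. The number of such $x$ with $|x| \leq P$ is
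\[
\ll \sum_{\e'}\ \sum_{Y \ll P} Y^{\#[\e]}\Big(\frac{P}{Y}\Big)^{\kappa(\e')} \ll P^{\kappa(\e)-1}\log P.
\]

We now use lemma \ref{affine} with $q_0 = 1$ and $\mathcal{B} = [-1,1]^M$, where we may assume that $\delta \leq 1/2$. M\"obius inversion shows that the number of primitive solutions with $|x| \leq P$ which define a point of $U_{\e}$ is
\[
\frac{\sigma_\infty}{\zeta(\kappa)}\Big(\prod_p\sigma_p\Big)P^\kappa + O(P^{\kappa-\delta}).
\]
Each rational point is counted twice. Taking $P = B^{1/\kappa}$ gives the asymptotic formula of theorem \ref{main}.

Assume that the smooth locus of $U_{\e}$ has points everywhere locally. Then $c_{\e} > 0$ by section \ref{densities}. Suppose that smooth points are prescribed over $\R$ and over finitely many fields $\Q_p$. We represent the $p$-adic points by primitive vectors, and approximate them by a class $x_0 \bmod q_0$. We take for $\mathcal{B}$ a small box around a representative of the real point. By section \ref{densities}, the main term of lemma \ref{affine} is positive. For large $P$, we thus obtain a rational point as close as we wish to all the prescribed points. Together with lemma \ref{integral}, this completes the proof of theorem \ref{main}.

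We turn to theorem \ref{curves}, so that $m=1$. Let $g : \PP^1 \to X$ be very free of degree $e$. Since $X$ is smooth, the Jacobian matrix of the $F_i$ defines a surjection $\mathcal{O}(e)^n \to \mathcal{O}(de)^r$. Its kernel is an extension of $g^*T_X$ by $\mathcal{O}$, and so has no $H^1$. The induced map on global sections is therefore onto, which means that $g$ is a smooth point of $U_e$.

The variety $X$ is Fano, hence geometrically rationally connected \cite{KMM}. So it has a very free curve of some degree $e_1$ over $\overline{\Q}$. By lemma \ref{integral}, the very free curves form a smooth and geometrically integral open subset of $U_{e_1}$. By the Lang--Weil estimate and Hensel's lemma, this subset has points over $\Q_p$ for all but finitely many $p$.

At the remaining places, including the real one, we use Koll\'ar's theorem \cite{Kol}: on a smooth projective geometrically rationally connected variety over a local field of characteristic zero, every rational point lies on a very free curve defined over that field. Let $e_0$ be the product of $e_1$ and the degrees of the finitely many curves obtained in this way. A very free curve remains very free after composition with $t \mapsto t^j$. Hence, for every positive multiple $e$ of $e_0$, the space $U_e$ has very free points over all the completions of $\Q$.

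Theorem \ref{main} now gives $c_e > 0$. It also shows that $U_e(\Q)$ is dense in the non-empty set of smooth real points, and so is Zariski dense in $U_e$. Since being very free is an open condition, this proves theorem \ref{curves}.

\end{document}
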